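\documentclass[12pt]{amsart}
\usepackage{enumerate,amssymb,geometry}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\swapnumbers

\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\W}{W}
\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\newcommand{\wtr}{\tr_{\mathrm{W}}}
\newcommand{\Un}{\mathbf{1}}
\newcommand{\Sup}{\Sigma^{\infty}_+}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\HZ}{\mathrm{H}\mathbb{Z}}

\newtheorem*{theorem*}{Theorem}
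\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newtheoremstyle{par}{}{}{}{}{}{.}{ }{}
\theoremstyle{par}
\newtheorem{para}[theorem]{}

\numberwithin{equation}{theorem}
\newcommand{\rref}[1]{(\ref{#1})}

\begin{document}

\title{The quadratic Euler characteristic of a Chow motive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Euler characteristic of a smooth projective variety, taken in the Grothendieck--Witt ring of an arbitrary base field, is determined by the Chow motive of the variety modulo two. To do so we construct a trace on Chow correspondences with values in the Witt ring. It comes from a tensor functor, attached to any separable quadratic field extension, from motives to modules over a quotient of Witt cohomology.
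\end{abstract}

\maketitle

\section*{Introduction}

A finite \'etale algebra over a field $k$ gives rise to a permutation representation of the Galois group, and to a trace form. Comparing the two is an old theme, of which Serre's formula for the Hasse--Witt invariant \cite{Serre} is the best known instance. Both objects have counterparts for a smooth projective variety $X$ of any dimension. The first becomes the Chow motive of $X$. The second becomes the \emph{quadratic Euler characteristic}
\[
\chi(X) \in \GW(k),
\]
the trace of the identity of $X$ in the motivic stable homotopy category $\SH(k)$, studied by Hoyois \cite{Hoyois-trace} and Levine \cite{Levine-aspects}. Levine and Raksit \cite{LR} identified it with the cup-product form on Hodge cohomology, over perfect fields of characteristic not two.

Is $\chi(X)$ determined by the Chow motive of $X$? There is no formal reason to expect this. Passing from motivic spectra to motives reduces an element of $\GW(k)$ to its rank. The motive does not determine the stable homotopy type: the surface $\Pp^1\times\Pp^1$ and the plane blown up at a point have the same motive, while their real loci are a torus and a Klein bottle. Nor is the trace in $\SH(k)$ of an endomorphism determined by the Chow class of its graph: the automorphism $x \mapsto ax$ of $\Pp^1$ has trace $\langle 1,-a\rangle$.

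The earlier results in this direction concern the first few invariants of $\chi(X)$. Its rank, signatures and discriminant can be read off from cohomological realisations (see \cite[\S2]{PP}), and Saito \cite{Saito} proposed a generalisation of Serre's formula, which he proved in a number of cases. To our knowledge the question has remained open for the form itself. We answer it as follows (see \rref{th:main}):

\begin{theorem*}
Let $X,Y$ be smooth projective varieties over an arbitrary field $k$. If their Chow motives with $\Zz/2$-coefficients are isomorphic, then $\chi(X)=\chi(Y)$ in $\GW(k)$.
\end{theorem*}

Here $\Zz/2$ may be replaced with any commutative ring in which $2$ is not invertible, for instance $\Zz$, and with no other ring \rref{ex:sharp}. In characteristic zero the theorem extends to open and singular varieties \rref{cor:measure}, and it has a consequence in which homotopy theory does not appear:

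\begin{corollary*}
Let $X,Y$ be connected smooth projective varieties of even dimension $d$ over a field of characteristic zero. If their Chow motives with $\Zz/2$-coefficients are isomorphic, then the quadratic spaces $H^d_{\mathrm{dR}}(X)$ and $H^d_{\mathrm{dR}}(Y)$ are isometric.
\end{corollary*}

Note that the isomorphism of motives is not assumed to respect Poincar\'e duality.\\

The example of $x\mapsto ax$ shows that the trace of $\SH(k)$ does not descend to correspondences. We construct a different trace, which is defined on correspondences and has the same value on the identity:

\begin{theorem*}
To each endomorphism $f$ of a Chow motive over $k$ is attached an element $\wtr(f)$ of the Witt ring $\W(k)$, in such a way that
\[
\wtr(f+g)=\wtr(f)+\wtr(g), \qquad \wtr(f\circ g)=\wtr(g\circ f),
\]
\[
\wtr(f\otimes g)=\wtr(f)\wtr(g),
\]
and that $\wtr(\id_X)$ is the Witt class of $\chi(X)$ for every smooth projective variety $X$.
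\end{theorem*}

In particular every Chow motive has an Euler characteristic in $\W(k)$. As another application we compute the Euler characteristic of the quotient of a variety by a group of odd order \rref{cor:Burnside}. In the appendix we describe $\wtr(f)$ explicitly when $f$ is a morphism of varieties, in terms of its points of period at most two.\\

The model for the construction is the case of a real variety $X$. The Euler characteristic of $X(\mathbb{R})$ is the Lefschetz number of complex conjugation on $X(\mathbb{C})$, and correspondences do act on the homology of $X(\mathbb{C})$. In general we replace $\mathbb{C}/\mathbb{R}$ with a quadratic extension of the rational function field $k(u)$, and $X(\mathbb{C})$ with the Weil restriction of $X$. The substitute for singular homology is provided by the next result (see \rref{th:realisation}).

\begin{theorem*}
Let $L/K$ be a separable quadratic field extension, and $A\in\SH(K)$ the quotient of the Witt cohomology spectrum by the transfers from $L$. Then the assignment $X \mapsto A\wedge \Sup R_{L/K}X$ extends to a colimit-preserving symmetric monoidal functor from motives over $L$ to $A$-modules.
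\end{theorem*}

Our main tools are the norms of Bachmann--Hoyois \cite{BH} and the trace formula of Hoyois \cite{Hoyois-trace}. The closest construction that we know of is Karpenko's Weil transfer of Chow motives \cite{Karpenko-Weil}, which is additive up to corestrictions \cite[Lemma~2.1]{Karpenko-SB}, and whose values are again Chow motives. That a norm becomes exact once transfers are killed is familiar from geometric fixed points in equivariant homotopy theory \cite{HHR}, and killing varieties without rational points is the principle behind Vishik's isotropic motives \cite{Vishik}.

We do not prove that $\chi$ is continuous for the dimension filtration used in motivic integration. Thus our results do not by themselves extend to the whole form the comparison of birational Calabi--Yau varieties made in \cite[\S7]{PP}.

\section{Notation and basic facts}

\begin{para}
\label{p:GW}
In this section $F$ is a field of any characteristic. We write $\GW(F)$ and $\W(F)$ for the Grothendieck--Witt and Witt rings of nondegenerate symmetric bilinear forms. An element of $\GW(F)$ is determined by its rank and its class in $\W(F)$. The group $\W(F)$ has no odd torsion, and
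\[
\bigcap_{n} 2^n\W(F)=0.
\]
(In characteristic two we have $2\W(F)=0$. Otherwise these facts follow from theorems of Pfister and Arason--Pfister, see \cite[VIII.3.2, X.5.2]{Lam}.) When $E$ is a finite \'etale $F$-algebra or $F$-scheme, we denote by $\Tr_{E/F}$ the transfer of forms along the trace map.
\end{para}

\begin{para}
\label{p:SH}
We let $\Sm_F$ be the category of smooth quasi-projective $F$-schemes. We view $\SH(F)$ as a presentable symmetric monoidal $\infty$-category with unit $\Un$, and write $[-,-]$ for homotopy classes of maps. Commutative algebras are understood in the sense of \cite{HA}. The suspension spectra of the pointed spaces $\Gm$ and $T=\Ab^1/\Gm\simeq\Sigma\Gm$ are denoted by the same letters.

Inverting the Hopf map $\eta\colon\Gm\to\Un$ yields a commutative algebra $\Un[\eta^{-1}]$, which is the colimit of the spectra $\Gm^{\wedge -n}$. By Morel's theorem \cite{Morel} we have
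\[
[\Un,\Un]=\GW(F) \quad\text{and}\quad [\Un,\Un[\eta^{-1}]]=\W(F)
\]
(see \cite[\S1]{Hoyois-trace} for the passage to imperfect fields).
\end{para}

\begin{para}
\label{p:traces}
An endomorphism $f$ of a dualisable object $E$ in a symmetric monoidal category has a trace $\tr(f)$, which is an endomorphism of the unit. Traces are preserved by symmetric monoidal functors, and satisfy $\tr(f\circ g)=\tr(g\circ f)$ and $\tr(f\otimes g)=\tr(f)\tr(g)$. In the categories that we consider they are additive in $f$. If $w$ denotes the exchange of factors of $E\otimes E$, then
\begin{equation}
\label{eq:swap}
\tr(w\circ(f\otimes f))=\tr(f^2).
\end{equation}

When $X$ is smooth and projective over $F$, the spectrum $\Sup X$ is dualisable. For a morphism $f\colon X\to X$ we write $\tr(f)=\tr(\Sup f)\in\GW(F)$, and we set $\chi(X)=\tr(\id_X)$.
\end{para}

\begin{para}
\label{p:Hoyois}
We will use the following results of Hoyois. Let $f$ be an endomorphism of a smooth projective $F$-scheme $X$, and $X^f$ its scheme of fixed points.
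\begin{enumerate}[(i)]
\item
\cite[Theorem~1.3]{Hoyois-trace} Assume that $X^f$ is smooth, and that $\id-df$ induces an automorphism $\varphi$ of its conormal sheaf $\mathcal{N}$. Then $\tr(f)=\int_{X^f}\langle\varphi\rangle\, d\chi$. In particular $\tr(f)$ depends only on the isomorphism class of the triple $(X^f,\mathcal{N},\varphi)$.

\item
\cite[Corollary~1.10]{Hoyois-trace} If $X^f$ is \'etale, then $\tr(f)=\Tr_{X^f/F}\langle\det(\id-df)\rangle$.

\item
\cite[Theorem~1.9 and \S5]{Hoyois-trace} Let $E/F$ be a finite separable field extension. The spectrum $\Sup\Spec E$ is self-dual, so that $[\Un,\Sup\Spec E]=\GW(E)$. The projection $\Sup\Spec E\to\Un$ induces the map $\Tr_{E/F}\colon\GW(E)\to\GW(F)$.
\end{enumerate}
\end{para}

\begin{para}
\label{p:t}
We endow $\SH(F)$ with the homotopy $t$-structure. Its connective part $\SH(F)_{\geq0}$ is generated under colimits and extensions by the spectra $\Gm^{\wedge j}\wedge\Sup X$, for $j\in\Zz$ and $X\in\Sm_F$. Morel's connectivity theorem (see \cite[Theorem~2.3]{Hoyois-MGL}) implies that
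\begin{equation}
\label{eq:connectivity}
[\Un,E]=0\quad\text{for $E\in\SH(F)_{\geq1}$.}
\end{equation}
Since $\SH(F)_{\geq0}$ is stable under smash products, the heart is a symmetric monoidal abelian category with right exact tensor product, and the truncation $E\mapsto E_{\leq0}$ is symmetric monoidal on connective spectra. Commutative algebras in the heart are the same as commutative algebras in $\SH(F)$ whose underlying spectrum lies in the heart. If $B$ is a connective commutative algebra, then $B\to B_{\leq0}$ is the universal map to such an algebra \cite[2.2.1.9, 2.2.1.10]{HA}.
\end{para}

\begin{para}
\label{p:DM}
Let $\HZ\in\SH(F)$ be the commutative algebra representing motivic cohomology; it is pulled back from the prime field. We denote by $\DM(F)$ the $\infty$-category of $\HZ$-modules, whose objects we call motives, and write $M(X)=\HZ\wedge\Sup X$. In characteristic zero this is Voevodsky's category \cite{RO}. The functor $\HZ\wedge-$ induces the rank map $\GW(F)\to\Zz$ on the endomorphisms of the unit.

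When $X,Y$ are smooth and projective, duality identifies $[M(X),M(Y)]$ with the group of Chow correspondences of degree zero from $X$ to $Y$, compatibly with compositions, products and graphs (see \cite[\S5]{Deglise} and \cite{Voevodsky-Chow}). In this way the category $\Chow(F)$ of covariant Chow motives with integral coefficients is a symmetric monoidal subcategory of the homotopy category of $\DM(F)$, consisting of dualisable objects.
\end{para}

\begin{lemma}
\label{lemm:cofibre}
The cofibre of the unit $\Un\to\HZ$ belongs to the subcategory of $\SH(F)$ generated under colimits and extensions by the spectra $T\wedge\Sup X$, for $X\in\Sm_F$.
\end{lemma}
\begin{proof}
By base change we may assume that $F$ is a prime field, hence perfect. Denote by $f_n$ the $n$-effective cover. By \cite[Theorem~10.5.1]{Levine-coniveau} the unit identifies $\HZ$ with the zeroth slice of $\Un$. Its cofibre is therefore
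\[
\Sigma f_1\Un\simeq T\wedge f_0(\Gm^{\wedge-1}).
\]
By \cite[Proposition~4~(2),(3)]{Bachmann}, the effective cover of a connective spectrum lies in the subcategory generated under colimits and extensions by the spectra $\Sup X$ with $X$ smooth. By Zariski descent it suffices to allow $X\in\Sm_F$. We conclude by applying this to the connective spectrum $\Gm^{\wedge-1}$.
\end{proof}

\section{Realising motives in Witt cohomology}
\numberwithin{theorem}{subsection}
\label{sect:realisation}

In this section we fix a separable quadratic field extension $L/K$, with nontrivial automorphism $\sigma$.

\subsection{Witt cohomology modulo transfers}

\begin{para}
\label{p:A}
Set $P=\Sup\Spec L\in\SH(K)$, and define a connective spectrum $C$ by the cofibre sequence
\begin{equation}
\label{eq:C}
\Un[\eta^{-1}]\wedge P\to\Un[\eta^{-1}]\to C.
\end{equation}
We set $A=C_{\leq0}$. In other words, if $\underline{\W}=\Un[\eta^{-1}]_{\leq0}$ denotes the Witt cohomology spectrum, then $A$ is the cokernel in the heart of the map $(\underline{\W}\wedge P)_{\leq0}\to\underline{\W}$. This map is $\underline{\W}$-linear, so its image is an ideal. Thus $A$ is a commutative $\underline{\W}$-algebra in the heart, and hence in $\SH(K)$ by \rref{p:t}. We denote by $\Mod_A$ the $\infty$-category of $A$-modules in $\SH(K)$.
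\end{para}

\begin{lemma}
\label{lemm:A}
The following hold:
\begin{enumerate}[(i)]
\item The Hopf map induces an isomorphism $A\wedge\Gm\simeq A$.
\item We have $A\wedge P=0$.
\item The unit of $A$ induces a ring isomorphism $\W(K)/\Tr_{L/K}\W(L)\simeq[\Un,A]$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first statement holds because $A$ is an algebra over $\Un[\eta^{-1}]$.

The functor $-\wedge P$ preserves connective spectra, and is its own right adjoint since $P$ is self-dual. It is therefore $t$-exact. The diagonal of $\Spec L$ provides a section of the projection $P\wedge P\to P$, so that $C\wedge P$ is the suspension of a retract of the connective spectrum $\Un[\eta^{-1}]\wedge P\wedge P$. Hence $A\wedge P=(C\wedge P)_{\leq0}=0$, proving (ii).

By \eqref{eq:connectivity} we have $[\Un,A]=[\Un,C]$, and the sequence \eqref{eq:C} identifies this group with the cokernel of
\[
\W(L)=[\Un,\Un[\eta^{-1}]\wedge P]\to[\Un,\Un[\eta^{-1}]]=\W(K).
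\]
As $\GW(L)\to\W(L)$ is surjective, this map is $\Tr_{L/K}$ by (\ref{p:Hoyois}.iii).
\end{proof}

\subsection{Exactness of the norm}

\begin{para}
\label{p:norm}
Let $F$ be a subfield of $L$, possibly $L$ itself. For $X\in\Sm_F$ we denote by $RX\in\Sm_K$ the Weil restriction of $X_L$ along $L/K$. It is projective when $X$ is so.

Composing the base change from $F$ to $L$ with the norm functor of Bachmann--Hoyois \cite[\S4]{BH}, we obtain a functor
\[
N\colon\SH(F)\to\SH(K).
\]
It is symmetric monoidal and preserves sifted colimits. We have $N(\Sup X)\simeq\Sup RX$ naturally in $X\in\Sm_F$, and $N(T)\simeq T\wedge T$. The functor $N$ is not additive. We consider the symmetric monoidal functor
\[
\Phi\colon\SH(F)\to\Mod_A,\quad E\mapsto A\wedge N(E).
\]
In view of (\ref{lemm:A}.i), for $X\in\Sm_F$ we have
\begin{equation}
\label{eq:Phi_T}
\Phi(T\wedge\Sup X)\simeq\Sigma^2A\wedge\Sup RX.
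\end{equation}
\end{para}

\begin{proposition}
\label{prop:exact}
The functor $\Phi$ preserves colimits.
\end{proposition}
\begin{proof}
Since $\Phi$ preserves sifted colimits, it suffices to show that it preserves finite sums. We have $\Phi(0)=0$ because $R\varnothing=\varnothing$. For $E,E'\in\SH(F)$, consider the natural map
\[
c_{E,E'}\colon\Phi(E)\oplus\Phi(E')\to\Phi(E\oplus E').
\]
The map $c_{\Un,\Un}$ is obtained by applying $A\wedge\Sup$ to the inclusion
\[
\Spec K\sqcup\Spec K\subset R(\Spec F\sqcup\Spec F)=\Spec K\sqcup\Spec K\sqcup\Spec L.
\]
It is an isomorphism by (\ref{lemm:A}.ii). As $\Phi$ is monoidal, for any $G\in\SH(F)$ the map $c_{G,G}$ may be identified with $\id_{\Phi(G)}\otimes_Ac_{\Un,\Un}$, hence is an isomorphism. Finally $c_{E,E'}$ is a retract of $c_{G,G}$ for $G=E\oplus E'$.
\end{proof}

\begin{corollary}
\label{cor:augmentation}
The space of maps of commutative $A$-algebras $\Phi(\HZ)\to A$ is contractible.
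\end{corollary}
\begin{proof}
By \rref{prop:exact}, the class of those $E\in\SH(F)$ such that the underlying spectrum of $\Phi(E)$ lies in $\SH(K)_{\geq2}$ is stable under colimits and extensions. It contains the spectra $T\wedge\Sup X$ by \eqref{eq:Phi_T}, and thus the cofibre of $\Un\to\HZ$ by \rref{lemm:cofibre}. So the cofibre of the unit $A\to\Phi(\HZ)$ lies in $\SH(K)_{\geq2}$.

It follows that $\Phi(\HZ)$ is connective, and that $A\to\Phi(\HZ)_{\leq0}$ is an isomorphism. By \rref{p:t}, composition with the unit is then an equivalence $\Map(\Phi(\HZ),A)\to\Map(A,A)$ between spaces of maps of commutative algebras. The space in the statement is its fibre over the identity.
\end{proof}

\subsection{Extension to motives}

\begin{para}
\label{p:modules}
Let us write $\Map^\otimes(-,-)$ for the space of colimit-preserving symmetric monoidal functors between two presentably symmetric monoidal $\infty$-categories. Composition with $\HZ\wedge-$ yields a map
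\begin{equation}
\label{eq:restriction}
\Map^\otimes(\DM(F),\Mod_A)\to\Map^\otimes(\SH(F),\Mod_A).
\end{equation}
By the universal property of categories of modules \cite[4.8.5.21]{HA}, its fibre over a functor $\Theta$ is the space of maps of commutative $A$-algebras $\Theta(\HZ)\to A$. (The functor associated with such a map is $M\mapsto\Theta(M)\otimes_{\Theta(\HZ)}A$.)
\end{para}

\begin{theorem}
\label{th:realisation}
Let $F$ be a subfield of $L$. There exists a colimit-preserving symmetric monoidal functor
\[
\Psi\colon\DM(F)\to\Mod_A
\]
together with a symmetric monoidal isomorphism $\Psi(\HZ\wedge-)\simeq\Phi$, and the space of such data is contractible. We have $\Psi(M(X))\simeq A\wedge\Sup RX$ naturally in $X\in\Sm_F$.
\end{theorem}
\begin{proof}
By \rref{prop:exact} the functor $\Phi$ is a point of the target of \eqref{eq:restriction}, and by \rref{cor:augmentation} the fibre over this point is contractible.
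\end{proof}

\begin{remark}
Taking $F=L$, we see that Chow correspondences between smooth projective $L$-schemes act on the $A$-cohomology of their Weil restrictions. When $L/K=\mathbb{C}/\mathbb{R}$ we have $[\Un,A]=\Zz$ and $(RX)(\mathbb{R})=X(\mathbb{C})$. This is the reason for regarding $\Psi$ as a substitute for the Betti realisation.
\end{remark}

\begin{para}
\label{p:iota}
Assume now that $F\subset K$. For $X\in\Sm_F$ and a $K$-scheme $S$ we have $(RX)(S)=X(S_L)$, so that $\sigma$ induces an involution $\iota$ of the $K$-scheme $RX$. Its fixed locus is $X_K$. Letting $w$ be the exchange of factors of $X\times_FX$, we have
\begin{equation}
\label{eq:twist}
RX=(X\times_FX\times_F\Spec L)/(w\times\sigma).
\end{equation}
Under this identification $\iota$ is induced by $w$, and $Rf$ is induced by $f\times f$ for any $f\colon X\to X$.

By \cite[\S6.1]{BH}, base changes and norms assemble into a functor from the $(2,1)$-category of spans of schemes with finite \'etale forward maps to symmetric monoidal $\infty$-categories, compatibly with $\Sup$ and Weil restrictions. The functor $N$ is the image of the span
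\[
\Spec F\leftarrow\Spec L\to\Spec K,
\]
of which $\sigma$ is an automorphism. We thus obtain a symmetric monoidal automorphism of $N$, whose value on $\Sup X$ is $\Sup\iota$. It induces an automorphism of $\Phi$.
\end{para}

\begin{corollary}
\label{cor:iota}
If $F\subset K$, the functor $\Psi$ admits a symmetric monoidal automorphism $\iota$ such that $\iota_{M(X)}=\id_A\wedge\Sup\iota$ for all $X\in\Sm_F$.
\end{corollary}
\begin{proof}
The fibre of \eqref{eq:restriction} over $\Phi$ being contractible, this map induces an isomorphism between the fundamental groups based at $\Psi$ and at $\Phi$. So the automorphism of $\Phi$ constructed in \rref{p:iota} lifts to $\Psi$.
\end{proof}

\section{A trace with values in the Witt ring}

From now on $k$ is an arbitrary field.

\subsection{A generic quadratic extension}

\begin{para}
\label{p:generic}
We will apply the results of \S\ref{sect:realisation} with $F=k$ and
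\[
L=k(y),\qquad\sigma(y)=1-y,\qquad K=k(u)\quad\text{where $u=y(1-y)$.}
\]
The extension $L/K$ is separable and quadratic in every characteristic. The determinant of its trace form in the basis $(1,y)$ is
\[
\delta=(2y-1)^2=1-4u=-N_{L/K}(2y-1).
\]

For $c\in K^\times$, let $\ell(c)\in k^\times$ be the quotient of the leading coefficients of a numerator and a denominator of $c$ in $k[u]$. There is a ring morphism
\[
s\colon\W(K)\to\W(k),\quad\langle c\rangle\mapsto\langle\ell(c)\rangle,
\]
namely the sum of the two residue maps at infinity with respect to the uniformiser $u^{-1}$ (see \cite[IV.1]{MH}). It is a retraction of the scalar extension $\W(k)\to\W(K)$.
\end{para}

\begin{lemma}
\label{lemm:s}
The morphism $s$ vanishes on $\Tr_{L/K}\W(L)$.
\end{lemma}
\begin{proof}
If $b\in k[y]$ has leading term $\beta y^n$, then $N_{L/K}(b)=b(y)b(1-y)$ has leading term $\beta^2(-y^2)^n$ as a polynomial in $y$, hence $\beta^2u^n$ as a polynomial in $u$. It follows that $\ell(N_{L/K}(b))$ is a square for every $b\in L^\times$.

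The group $\W(L)$ is generated by the classes $\langle a\rangle$ for $a\in L^\times$. The binary form $\Tr_{L/K}\langle a\rangle$ has determinant $\delta N_{L/K}(a)=-N_{L/K}(b)$, where $b=(2y-1)a$. If this form is alternating, its Witt class is zero. Otherwise it is isometric to $\langle c,-cN_{L/K}(b)\rangle$ for some $c\in K^\times$, and its image under $s$ is $\langle\ell(c),-\ell(c)\rangle=0$.
\end{proof}

In view of (\ref{lemm:A}.iii), we obtain a ring morphism $s\colon[\Un,A]\to\W(k)$. Its source is the ring of endomorphisms of the unit of $\Mod_A$.

\subsection{The Witt trace}

\begin{definition}
\label{def:wtr}
Let $M\in\DM(k)$ be a dualisable motive, and $f$ an endomorphism of $M$. The $A$-module $\Psi(M)$ is dualisable, and using the automorphism of \rref{cor:iota} we define the \emph{Witt trace}
\[
\wtr(f)=s\big(\tr(\iota_M\circ\Psi(f))\big)\in\W(k).
\]
\end{definition}

\begin{proposition}
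\label{prop:wtr}
Let $M,M'\in\DM(k)$ be dualisable.
\begin{enumerate}[(i)]
\item The map $\wtr\colon[M,M]\to\W(k)$ is additive.
\item For $f\colon M\to M'$ and $g\colon M'\to M$, we have $\wtr(g\circ f)=\wtr(f\circ g)$.
\item For $f\colon M\to M$ and $g\colon M'\to M'$, we have $\wtr(f\otimes g)=\wtr(f)\wtr(g)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The first statement holds because $\Psi$ is additive. Since $\iota$ is natural, we have
\[
\tr(\iota_M\circ\Psi(g)\circ\Psi(f))=\tr(\Psi(g)\circ\iota_{M'}\circ\Psi(f))=\tr(\iota_{M'}\circ\Psi(f)\circ\Psi(g)),
\]
whence (ii). Since $\Psi$ and $\iota$ are monoidal, the endomorphism $\iota_{M\otimes M'}\circ\Psi(f\otimes g)$ is the tensor product of $\iota_M\circ\Psi(f)$ and $\iota_{M'}\circ\Psi(g)$. This gives (iii), as $s$ is a ring morphism.
\end{proof}

\begin{para}
\label{p:graph}
Let $f$ be an endomorphism of a smooth projective $k$-scheme $X$. We will write $\wtr(f)$ instead of $\wtr(M(f))$. By \rref{th:realisation} and \rref{cor:iota}, the endomorphism $\iota_{M(X)}\circ\Psi(M(f))$ is the image of $\Sup(\iota\circ Rf)$ under the symmetric monoidal functor $A\wedge-$. Therefore $\wtr(f)$ is the image under $s$ of the Witt class of
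\[
\tr(\iota\circ Rf\colon RX\to RX)\in\GW(K).
\]
\end{para}

\subsection{Automorphisms of odd order}

\begin{proposition}
\label{prop:odd}
Let $X$ be a smooth projective $k$-scheme, and $g$ an automorphism of $X$ whose order $m$ is odd and invertible in $k$. Then $\wtr(g)$ is the Witt class of $\tr(g^2)\in\GW(k)$. In particular $\wtr(\id_X)$ is the Witt class of $\chi(X)$.
\end{proposition}
\begin{proof}
Set $h=\iota\circ Rg$. By \rref{p:graph}, and since $s$ is a retraction of the scalar extension, it suffices to prove that
\begin{equation}
\label{eq:constant}
\tr(h)=\tr(g^2)_K\in\GW(K).
\end{equation}

Assume first that the characteristic of $k$ is not two. We compare $h$ with the automorphism $h'=w\circ(g\times g)$ of $(X\times_kX)_K$. Both have order dividing $2m$, which is invertible in $K$. Thus their fixed loci are smooth, and the tangent bundle of each fixed locus is the subbundle of invariants in the ambient tangent bundle. The normal bundle has no nonzero invariants in any fibre, so that (\ref{p:Hoyois}.i) applies to $h$ and $h'$.

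The automorphisms $\iota$ and $Rg$ commute and have coprime orders, hence both are powers of $h$. It follows that the fixed locus of $h$ is $(X^g)_K\subset X_K\subset RX$. In the same way, the fixed locus of $h'$ is $(X^g)_K$, embedded diagonally. Let $V$ be the restriction to $(X^g)_K$ of the tangent bundle of $X_K$. The tangent bundle of $RX$ restricts to $V\otimes_KL$, on which $h$ acts by $dg\otimes\sigma$. That of $(X\times_kX)_K$ restricts to $V\otimes_K(K\times K)$, on which $h'$ acts by $dg\otimes w$. Now $(L,\sigma)$ and $(K\times K,w)$ are isomorphic as $K$-vector spaces with an involution. So these two bundles are equivariantly isomorphic, and so are their quotients by the invariants. We deduce from (\ref{p:Hoyois}.i) that $\tr(h)=\tr(h')$, and \eqref{eq:constant} follows from \eqref{eq:swap}.

Assume now that $k$ has characteristic two. Then $\Spec k[y]\to\Spec k[u]=\Ab^1$ is an \'etale double cover. The Weil restriction of $X\times_k\Spec k[y]$ along this cover is smooth and proper over $\Ab^1$, and carries an automorphism $\tilde h$ defined by the same formula as $h$. Its suspension spectrum is dualisable in $\SH(\Ab^1)$ by \cite[\S3]{Hoyois-trace}. By homotopy invariance, the trace of $\tilde h$ in $\SH(\Ab^1)$ is pulled back from an element $\alpha\in\GW(k)$. Restricting to the generic point gives $\tr(h)=\alpha_K$. Over the point $u=0$ the cover is split, so the fibre of $\tilde h$ is the automorphism $w\circ(g\times g)$ of $X\times_kX$. Thus $\alpha=\tr(g^2)$ by \eqref{eq:swap}.
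\end{proof}

\section{Applications to Euler characteristics}

\subsection{Chow motives}

\begin{para}
\label{p:coefficients}
When $\Lambda$ is a commutative ring, the category $\Chow(k,\Lambda)$ of Chow motives with coefficients in $\Lambda$ is obtained from $\Chow(k)$ by tensoring the groups of morphisms with $\Lambda$, and then adding the images $(M,e)$ of the idempotents $e\in\End(M)\otimes\Lambda$.

Consider the ring $\Gamma=\Zz\times\W(k)$, which contains $\GW(k)$ by \rref{p:GW}. For an endomorphism $f$ in $\Chow(k)$, set
\[
t(f)=(\tr(f),\wtr(f))\in\Gamma,
\]
where $\tr(f)\in\Zz$ is the ordinary trace. We extend $t$ by $\Lambda$-linearity. If $(M,e)\simeq(M',e')$, then $e=g\circ f$ and $e'=f\circ g$ for some $f,g$, so that $t(e)=t(e')$ by (\ref{prop:wtr}.ii). It follows likewise from \rref{prop:wtr} that $t(e\oplus e')=t(e)+t(e')$ and $t(e\otimes e')=t(e)t(e')$ for any idempotents $e,e'$. We obtain a ring morphism
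\[
\chi_\Lambda\colon K_0(\Chow(k,\Lambda))\to\Gamma\otimes\Lambda,\quad[M,e]\mapsto t(e).
\]
By \rref{p:DM} and \rref{prop:odd}, for every smooth projective $k$-scheme $X$ we have
\begin{equation}
\label{eq:chi_Lambda}
\chi_\Lambda[M(X)]=\chi(X)\otimes1.
\end{equation}
\end{para}

\begin{theorem}
\label{th:main}
Let $\Lambda$ be a commutative ring in which $2$ is not invertible. Let $X,Y$ be smooth projective $k$-schemes whose motives have the same class in $K_0(\Chow(k,\Lambda))$. Then $\chi(X)=\chi(Y)$ in $\GW(k)$.
\end{theorem}
\begin{proof}
By assumption there are mutually inverse morphisms
\[
f\colon M(X)\oplus Q\to M(Y)\oplus Q,\qquad g\colon M(Y)\oplus Q\to M(X)\oplus Q
\]
for some $Q\in\Chow(k,\Lambda)$. Adding a further summand, we may assume that $Q$ is an object of $\Chow(k)$. The morphisms $f,g$ and the relations $g\circ f=\id$ and $f\circ g=\id$ are defined over a finitely generated subring of $\Lambda$. Since $2$ is not invertible in this subring, it lies in a maximal ideal, whose residue field is finite. We may thus assume that $\Lambda$ is a finite field of characteristic two.

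Let $n\geq1$, and let $\Lambda_n$ be the ring of Witt vectors of length $n$ over $\Lambda$. It is a free $\Zz/2^n$-module, and $\Lambda_n/2=\Lambda$. Lift $f,g$ to morphisms $f_n,g_n$ with coefficients in $\Lambda_n$. The composites $g_n\circ f_n$ and $f_n\circ g_n$ are congruent to the identity modulo the nilpotent element $2$, hence are invertible. Thus $f_n$ is an isomorphism, and \eqref{eq:chi_Lambda} shows that $\chi(X)-\chi(Y)$ vanishes in $\Gamma\otimes\Lambda_n$. As $\Lambda_n$ is faithfully flat over $\Zz/2^n$, this means that
\[
\chi(X)-\chi(Y)\in2^n\Gamma.
\]
This holds for all $n$, and $\bigcap_n2^n\Gamma=0$ by \rref{p:GW}.
\end{proof}

\begin{example}
\label{ex:sharp}
The theorem fails for every ring $\Lambda$ in which $2$ is invertible. Let $k=\Qq(a,b)$ be the field of rational functions in two variables, and set
\begin{align*}
X&=\Spec k(\sqrt a,\sqrt b)\sqcup\Spec k\sqcup\Spec k,\\
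Y&=\Spec k(\sqrt a)\sqcup\Spec k(\sqrt b)\sqcup\Spec k(\sqrt{ab}).
\end{align*}
Over $\Zz[1/2]$, each of the two permutation representations of the Galois group $(\Zz/2)^2$ is the sum of the three nontrivial characters and of three copies of the trivial one. Hence $M(X)\simeq M(Y)$ in $\Chow(k,\Lambda)$. On the other hand, by (\ref{p:Hoyois}.ii) we have
\[
\chi(X)=\langle1,a,b,ab\rangle+\langle1,1\rangle,\qquad\chi(Y)=\langle2\rangle\langle1,a,b,ab\rangle+\langle2,2\rangle.
\]
Since $\langle2,2\rangle=\langle1,1\rangle$, the Witt class of $\chi(X)-\chi(Y)$ is $\langle1,-2\rangle\langle1,a\rangle\langle1,b\rangle$. Taking second residues at $a=0$ and then at $b=0$ yields $\langle1,-2\rangle$, which is nonzero in $\W(\Qq)$.
\end{example}

\subsection{Fields of characteristic zero}

In this section we assume that $k$ has characteristic zero.

\begin{corollary}
\label{cor:deRham}
Let $X,Y$ be connected smooth projective $k$-schemes of even dimension $d$, such that $M(X)\simeq M(Y)$ in $\Chow(k,\Zz/2)$. Then the cup-product forms on $H^d_{\mathrm{dR}}(X/k)$ and $H^d_{\mathrm{dR}}(Y/k)$ are isometric.
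\end{corollary}
\begin{proof}
The Witt class of $\chi(X)$ is that of the form on $H^d_{\mathrm{dR}}(X/k)$, by \cite[Theorem~1.3]{LR} and the comparison of the Hodge and de Rham forms in \cite[\S2]{PP}. By \rref{th:main} the two forms are thus Witt equivalent, and it remains to see that they have the same rank.

As in the proof of \rref{th:main}, the motives of $X$ and $Y$ are isomorphic with coefficients in $\Zz/2^n$ for all $n$. So the \'etale cohomology groups $H^d(X_{\bar k},\Zz/2^n)$ and $H^d(Y_{\bar k},\Zz/2^n)$ have the same order. If $b$ is the $d$-th Betti number of $X$, the first order is $2^{nb}$ up to a factor which is bounded independently of $n$, and similarly for $Y$. Hence the Betti numbers agree.
\end{proof}

\begin{para}
\label{p:measures}
Every element of the Grothendieck ring of varieties $K_0(\Var_k)$ is of the form $[X]-[Y]$ with $X,Y$ smooth and projective. There are ring morphisms
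\[
\chi_c\colon K_0(\Var_k)\to\GW(k)\quad\text{and}\quad\mu_\Lambda\colon K_0(\Var_k)\to K_0(\Chow(k,\Lambda)),
\]
mapping the class of a smooth projective scheme $X$ to $\chi(X)$ and $[M(X)]$ respectively. For the first see \cite[Theorem~2.13]{ABOWZ}. The second is due to Gillet--Soul\'e \cite{GS} (see also \cite{Bittner}).
\end{para}

\begin{corollary}
\label{cor:measure}
Let $\Lambda$ be a commutative ring and $x\in K_0(\Var_k)$. Then $\chi_\Lambda(\mu_\Lambda(x))=\chi_c(x)\otimes1$. If $2$ is not invertible in $\Lambda$ and $\mu_\Lambda(x)=0$, then $\chi_c(x)=0$.
\end{corollary}
\begin{proof}
Write $x=[X]-[Y]$ as in \rref{p:measures}, and apply \eqref{eq:chi_Lambda} and \rref{th:main}.
\end{proof}

\begin{corollary}
\label{cor:Burnside}
Let $G$ be a finite group of odd order $m$, acting on a smooth projective $k$-scheme $X$. Then
\[
m\cdot\chi_c[X/G]=\sum_{g\in G}\tr(g)\in\GW(k).
\]
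\end{corollary}
\begin{proof}
Set $\Lambda=\Zz[1/m]$, and consider the idempotent $e=m^{-1}\sum_gM(g)$. Let us first check that $\mu_\Lambda[X/G]=[M(X),e]$. By \cite[\S5.3, \S6]{Bondarko}, the group $K_0(\Chow(k,\Lambda))$ maps isomorphically to the Grothendieck group of Voevodsky's geometric motives with coefficients in $\Lambda$. Motives with compact support are additive \cite[\S4.1]{Voevodsky-DM}, so the image of $\mu_\Lambda[X/G]$ is the class of the motive of the projective scheme $X/G$. Now for any $U\in\Sm_k$, the group $G$ permutes transitively the prime finite correspondences from $U$ to $X$ lying over a given prime finite correspondence from $U$ to $X/G$, and their degrees over it divide $m$. Hence the presheaf of $\Lambda$-modules with transfers represented by $X/G$ is the image of $e$ acting on the one represented by $X$. This proves the claim.

By \rref{cor:measure} we deduce that $m\cdot\chi_c[X/G]=\sum_gt(M(g))$ in $\Gamma\otimes\Lambda$, and therefore in $\Gamma$, which has no odd torsion \rref{p:GW}. The first component of $t(M(g))$ is the rank of $\tr(g)$. The second is the Witt class of $\tr(g^2)$ by \rref{prop:odd}. To conclude, observe that $g\mapsto g^2$ is a permutation of $G$.
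\end{proof}

\appendix
\section{Points of period two}
\numberwithin{theorem}{section}

The definition of the Witt trace is rather indirect. In this appendix we compute it for a morphism of varieties satisfying a transversality condition. We assume that the characteristic of $k$ is not two.

\begin{para}
\label{p:period}
Let $f$ be an endomorphism of a smooth projective $k$-scheme $X$. Assume that the scheme $Y$ of fixed points of $f^2$ is \'etale over $k$, so that the function
\[
\Delta=\det(\id-d(f^2))
\]
is invertible on $Y$. The morphism $f$ restricts to an involution of $Y$. We have $Y=X^f\sqcup Y'$, where $f$ acts freely on $Y'$. Let $Z=Y'/f$ be the scheme of cycles of length two, and choose an invertible function $c$ on $Z$ such that $Y'=Z[\sqrt c]$. The identity $\det(\id-\alpha\beta)=\det(\id-\beta\alpha)$ shows that $\Delta$ is invariant under $f$, hence descends to $Z$.
\end{para}

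\begin{proposition}
\label{prop:period}
In the situation of \rref{p:period}, we have in $\W(k)$
\[
\wtr(f)=\Tr_{X^f/k}\langle\Delta\rangle+\Tr_{Z/k}\langle2\Delta,-2c\Delta\rangle.
\]
In particular the right-hand side depends only on the class of the graph of $f$ in the Chow group of $X\times_kX$.
\end{proposition}
\begin{proof}
By \eqref{eq:twist}, the endomorphism $h=\iota\circ Rf$ of $RX$ becomes $(x_1,x_2)\mapsto(f(x_2),f(x_1))$ over $L$. The map $x\mapsto(x,f(x))$ identifies the fixed locus of the latter with $Y_L$, and $w$ restricts to $f$ on it. Since $L=K(\sqrt\delta)$, the fixed locus of $h$ is
\[
(Y\times_k\Spec L)/(f\times\sigma)=(X^f)_K\sqcup Z_K[\sqrt{c\delta}].
\]
At the point $(x,f(x))$ we have
\[
\det(\id-dh)=\det\begin{pmatrix}\id&-df_{f(x)}\\-df_x&\id\end{pmatrix}=\det(\id-df_{f(x)}\circ df_x)=\Delta(x).
\]
The trace form of $Z_K[\sqrt{c\delta}]$ over $Z_K$ is $\langle2,2c\delta\rangle$. Thus (\ref{p:Hoyois}.ii) yields, in $\GW(K)$,
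\[
\tr(h)=\big(\Tr_{X^f/k}\langle\Delta\rangle\big)_K+\big(\Tr_{Z/k}\langle2\Delta\rangle\big)_K+\langle\delta\rangle\big(\Tr_{Z/k}\langle2c\Delta\rangle\big)_K.
\]
As $s\langle\delta\rangle=\langle-4\rangle=\langle-1\rangle$, the formula follows from \rref{p:graph}.
\end{proof}

\begin{example}
By \rref{prop:odd}, the identity of the Lefschetz motive has Witt trace $\chi(\Pp^1)-1=-1\in\W(k)$. If $M(X)$ is a sum of Tate motives, it then follows from \rref{prop:wtr} that the expression in \rref{prop:period} is the image of the integer
\[
\sum_i(-1)^i\tr\big(f_*\colon\CH_i(X)\to\CH_i(X)\big).
\]
For an endomorphism of $\Pp^1$ of degree $n$ this integer is $1-n$.

For instance let $f(x)=x^2+a$, and assume that $D=1-4a$ is different from $0$ and $4$. We have $\Delta=1$ at infinity, and $\Delta=-D\mp2\sqrt D$ at the two other fixed points. There is a single cycle of length two, for which we may take $c=\Delta=D-4$. We obtain the relation
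\[
\langle1\rangle+\langle-2D\rangle\langle1,D-4\rangle+\langle2(D-4),-2\rangle=-1\in\W(k).
\]
It can be verified directly, using the fact that the form $\langle1,D-4\rangle$ represents $D$.
\end{example}

\end{document}
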